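\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
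\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title[Brauer classes on abelian varieties]{Specialising Brauer classes and fibrations on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05; 11G10, 14F22, 14D10.}

\begin{abstract}
An analogue of Hilbert's irreducibility theorem is established for Brauer classes, and for local solubility in families, over any abelian variety of large Mordell--Weil rank that has no elliptic factor. It is deduced from a Chebotarev theorem for the primes at which rational points meet a divisor transversely. Nothing is assumed about the divisor, the endomorphism ring or Wieferich primes.
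\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A sieve can only remove points if some of them fall into the forbidden residue classes. On a Fano variety this is guaranteed by the equidistribution of rational points. Browning and Loughran \cite{BL} used that property to show that thin sets are negligible, and that so are the everywhere locally soluble members of suitable families. The second application takes place modulo $\fp^2$. A fibre is shown to have no $\fp$-adic point by checking that its parameter meets the degeneracy locus \emph{transversely} above $\fp$, at a point whose Frobenius element lies in a prescribed set.

In this paper the base is an abelian variety $A$ over a number field $k$, and two new difficulties appear. The reduction of $A(k)$ modulo $\fp$ is a subgroup of unknown index, which might miss a given divisor altogether. Moreover, the reduction modulo $\fp^2$ need not be any larger than the reduction modulo $\fp$. This is the analogue of $\fp$ being a Wieferich prime, and when it happens a point cannot be moved inside its residue class so as to become transverse. We shall overcome both difficulties when $A$ has large rank and no elliptic factor.

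\subsection{Specialisation on abelian varieties}\label{s:intro1}

\subsubsection{Large subgroups}
Let $g=\dim A\geq 1$. We work with the following groups of rational points.

\begin{definition}
A subgroup $\Gamma\subset A(k)$ is \emph{large} if there are geometrically simple abelian subvarieties $A_1,\dots,A_s\subset A$, defined over $k$, such that the addition map $A_1\times\dots\times A_s\to A$ is an isogeny and
$$
\rank\,(\Gamma\cap A_i(k))\geq 6g\dim A_i\quad\text{for each $i$.}
$$
\end{definition}

For geometrically simple $A$ this just says that $\rank\Gamma\geq 6g^2$. A large group is Zariski dense, and its subgroups of finite index are again large. Non-zero abelian varieties have infinite rank over $\bar k$ \cite{FJ}. Hence for any $A$ there is a finite extension $k_0/k$ such that $A(k')$ is large for every number field $k'\supset k_0$.

We give $\Gamma$ its profinite topology, and by a \emph{coset} of $\Gamma$ we always mean a coset of a subgroup of finite index. Thus a set is \emph{nowhere dense} if every coset contains a smaller coset that avoids it. Finite unions of such sets are nowhere dense. For $x_0\in A(k)$ and $m\in\NN$ we have the \'etale covering
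$$
\lambda_{x_0,m}:A\to A,\quad x\mapsto x_0+mx.
$$

\emph{For the rest of \S\ref{s:intro1} we assume that $A\otimes\bar k$ contains no elliptic curve and that $\Gamma\subset A(k)$ is large.}

\subsubsection{Brauer groups}
Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ}, building on \cite{Zan}, proved Hilbert's irreducibility theorem for abelian varieties. Their result shows that the points which lift to a ramified cover are nowhere dense, so that \'etale coverings are the only obstruction. Our first theorem is the corresponding statement one cohomological degree higher. Zero loci of Brauer classes were first studied, over projective space, by Serre \cite{Ser90}.

\begin{theorem}\label{t:Brauer}
Let $U\subset A$ be a dense open subset and let $b\in\Br U$. Then exactly one of the following holds:
\begin{enumerate}
\item $\lambda_{x_0,m}^*b=0$ in $\Br k(A)$, for some $x_0\in\Gamma$ and $m\in\NN$;
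\item the set $\{x\in\Gamma\cap U(k): b(x)=0\}$ is nowhere dense in $\Gamma$.
\end{enumerate}
\end{theorem}

The field $k$ and the group $\Gamma$ do not depend on $b$. Taking $b$ to be the class of a conic, we see that a conic bundle over $A$ with a rational point in every fibre above $\Gamma$ acquires a rational section on one of the coverings $\lambda_{x_0,m}$.

The earlier results of this kind that we know of concern elliptic curves. Berg and Nakahara \cite{BN} showed that the soluble fibres of certain conic bundles contain no coset, for curves satisfying a Galois genericity condition. Bhakta, Loughran, Rydin Myerson and Nakahara \cite{BLRN} obtained the stronger conclusion of density zero for the multiples of one point, and they identify Wieferich primes as a principal obstacle. Both papers need a non-split fibre above a rational point. Theorem~\ref{t:Brauer} has no such hypothesis, and the ramification locus of $b$ may have no rational point at all.

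\begin{example}
Let $a\in k^*$ be a non-square, and let $f\in k(A)^*$ have a simple zero along a smooth ample divisor $D$. Then
$$
\{x\in\Gamma: f(x)=u^2-av^2\text{ for some }u,v\in k\}
$$
is nowhere dense. Indeed, $\lambda_{x_0,m}^{-1}(D)$ is smooth and ample, and so geometrically integral. The pull-back of the quaternion algebra $(a,f)$ is therefore ramified along it, which rules out the first alternative in Theorem~\ref{t:Brauer}.
\end{example}

\subsubsection{Fibrations}
Let $\pi:Y\to A$ be a proper dominant morphism from a smooth integral variety, with geometrically integral generic fibre. For a prime divisor $D\subset A$, choose a finite Galois extension of $k(D)$ over which the geometric components of the fibre above the generic point of $D$ are defined. Let $G_D$ be its Galois group and let $\Theta_D\subset G_D$ consist of the elements that fix no component of multiplicity one. The invariant of Loughran and Smeets \cite{LS} is
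$$
\Delta(\pi)=\sum_D\frac{\#\Theta_D}{\#G_D}.
$$
Write $\pi_{x_0,m}$ for the pull-back of $\pi$ along $\lambda_{x_0,m}$. For $x_0\in\Gamma$, the number $\Delta(\pi_{x_0,m})$ only depends on $x_0\bmod m\Gamma$. Let $\Gamma(B)$ be the set of $x\in\Gamma$ with N\'eron--Tate height at most $B$, with respect to a symmetric ample divisor, and put
$$
\omega_\pi(x,B)=\#\{\fp:\Norm\fp\leq B,~Y_x(k_\fp)=\emptyset\}.
$$

\begin{theorem}\label{t:fibration}
There exists $m\in\NN$, depending only on $\pi$, with the following properties.
\begin{enumerate}
\item If $\Delta(\pi_{x_0,m})>0$ for all $x_0\in\Gamma$, then the $x\in\Gamma$ for which $Y_x$ is everywhere locally soluble form a nowhere dense set.
\item If $\Delta_\Gamma(\pi)$ denotes the mean of $\Delta(\pi_{x_0,m})$ over $x_0\in\Gamma/m\Gamma$, then
$$
\frac{1}{\#\Gamma(B)}\sum_{x\in\Gamma(B)}\omega_\pi(x,B)\geq\Delta_\Gamma(\pi)\log\log B+O(1).
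$$
\end{enumerate}
\end{theorem}

The first part is a topological counterpart of \cite[Thm.~1.4]{BL}, in a setting where equidistribution is not available. The second should be compared with work of Loughran and Sofos \cite{LSo} over projective space, where $\Delta(\pi)$ governs the mean number of obstructing primes.

\subsubsection{Powerful points}
Our last application says that the values taken by a divisor on a coset cannot all be powerful.

\begin{theorem}\label{t:powerful}
Let $Z\subset A$ be a non-zero reduced effective divisor and let $S$ be a finite set of primes containing those of bad reduction. Then the $x\in\Gamma$ that meet $Z$ transversely above no prime $\fp\notin S$ form a nowhere dense set.
\end{theorem}

The same assertion for the divisor $\{1\}\subset\mathbb{G}_{\mathrm m}$ and the group $2^{\ZZ}$ would imply that there are infinitely many non-Wieferich primes, a fact only recently proved by Bachmann \cite{Bac}. Our argument does not produce such primes. It shows that they are not needed in higher dimension.

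\subsection{A Chebotarev theorem for divisors}

The results above all come from one equidistribution statement, in which $A$ may be any abelian variety. Call a smooth $k$-variety $V$, equipped with a morphism to $A$, \emph{saturated} if $\pi_1(V_0)\to\pi_1(A\otimes\bar k)$ is surjective for each geometric component $V_0$ of $V$.

Let $D\subset A$ be a prime divisor and let $D^\circ\subset D$ be a smooth dense open subset. Let $V\to D^\circ$ be a connected finite \'etale Galois cover with group $G$, and let $\Theta\subset G$ be stable under conjugation. We spread these objects out away from a finite set of primes, writing $\cD$ and $\cD^\circ$ for the models of $D$ and $D^\circ$. Put
\begin{align*}
\Sigma_\fp&=\{z\in\cD^\circ(\FF_\fp):\Frob_z\in\Theta\},\\
\Omega_\fp&=\{x\in\Gamma: x\bmod\fp\in\Sigma_\fp,~\text{$x$ meets $D$ transversely above $\fp$}\}.
\end{align*}
The set $\Omega_\fp$ is a finite union of cosets, and so has a density $\mu(\Omega_\fp)$ in $\Gamma$.

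\begin{theorem}\label{t:Cheb}
Assume that $\Gamma$ is large and that $V$ is saturated. Then there exist $\eta>0$ and a set of primes $\cP$, omitting $O(X^{1-\eta})$ primes of norm at most $X$, such that
$$
\mu(\Omega_\fp)=\frac{\#\Sigma_\fp}{(\Norm\fp)^g}+O\left((\Norm\fp)^{-1-\eta}\right)
$$
for $\fp\in\cP$. Moreover,
$$
\sum_{\substack{\fp\in\cP\\ \Norm\fp\leq X}}\mu(\Omega_\fp)=\frac{\#\Theta}{\#G}\log\log X+O(1).
$$
\end{theorem}

There are two main ingredients. The first is local. It says that a big subgroup of the points of $A$ modulo $p^2$ is rarely tangent to $D$, even if it injects into the points modulo $p$. Working modulo $p^2$ in this way goes back to Raynaud \cite{Ray} and Buium \cite{Bui} in their work on the Manin--Mumford conjecture, but their bounds exceed the total number of $\FF_p$-points. We obtain a saving by Stepanov's method, modelled on the treatment of the truncated logarithm by Mit'kin \cite{Mit} and Heath-Brown \cite{HB}. The second ingredient is a lower bound for the reductions of $\Gamma$. It comes from a zero estimate and an interpolation determinant.

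Two limitations should be stated plainly. We prove nothing for groups of small rank. Also, one expects the nowhere dense sets above to have density zero, and we do not prove this. It would follow if the sets $\Omega_\fp$ were suitably independent, but we cannot exclude that many primes have reduction maps with the same kernel. This is a form of Kowalski's problem of ``elliptic twins'' \cite{Kow}.

\subsection*{Layout of the paper}
The local estimate occupies \S\ref{s:local} and the reductions of $\Gamma$ are studied in \S\ref{s:orders}. Theorem~\ref{t:Cheb} is proved in \S\ref{s:Cheb}, and Theorems~\ref{t:Brauer}, \ref{t:fibration} and~\ref{t:powerful} are deduced from it in \S\ref{s:apps}.

\subsection*{Notation}
For a non-zero prime ideal $\fp\subset\fo_k$ we write $\FF_\fp$, $\Norm\fp$ and $\fo_\fp$ for the residue field, the norm and the completed local ring. The letter $S$ denotes a finite set of primes, which we enlarge whenever this is convenient. In particular $A$ extends to an abelian scheme $\cA$ over $\fo_{k,S}$, and other models over this ring are also denoted by calligraphic letters. The model of a divisor $D$ is its closure $\cD$. A point $x\in A(k)$ \emph{meets $D$ transversely above $\fp$} if it lies on $\cD$ modulo $\fp$ but not modulo $\fp^2$. We write $\Gamma_\fp$ for the image of $\Gamma$ in $\cA(\FF_\fp)$. Implied constants never depend on $\fp$.

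\section{Transversality modulo \texorpdfstring{$p^2$}{p2}}\label{s:local}

In this section $D\subset A$ is a prime divisor, none of whose geometric components is a translate of an abelian subvariety. In particular $g\geq2$. We take $\fp\notin S$ such that $\fo_\fp=\ZZ_p$, and we may assume that $p$ is large. Implied constants depend only on $A$ and $D$. Our aim is the following result.

\begin{proposition}\label{p:local}
Let $H\subset\cA(\ZZ/p^2\ZZ)$ be a subgroup whose image in $\cA(\FF_p)$ has index $I<p$. Then
$$
\#\left(H\cap\cD(\ZZ/p^2\ZZ)\right)\ll\frac{I\,\#H}{p^{4/3}}.
$$
\end{proposition}

\subsection{Slicing by curves}
Let $\omega_1,\dots,\omega_g$ be a basis for the invariant $1$-forms on $A$. Choose an affine open subset $U\subset A$ meeting $D$, with \'etale coordinates $s_1,\dots,s_g$, such that $D\cap U$ is given by $s_g=0$. Let $\partial_1,\dots,\partial_g$ be the dual vector fields and write
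$$
\d s_g=\sum_i b_i\omega_i,\qquad \omega_i=\sum_j u_{ij}\,\d s_j.
$$
We set $t=s_1$, $\partial=\partial_1$ and $u_i=u_{i1}$.

\begin{lemma}\label{l:coords}
One can choose $U$ and the coordinates so that
\begin{equation}\label{eq:curved}
\sum_i b_iu_i=0\quad\text{and}\quad\sum_i b_i\,\partial u_i\in\OO(U)^*.
\end{equation}
\end{lemma}

\begin{proof}
We have $\sum_ib_iu_{ij}=0$ for $j<g$, which gives the first relation. For $j,l<g$ put
$$
Q_{jl}=\sum_ib_i\,\partial_lu_{ij}=-\sum_iu_{ij}\,\partial_lb_i.
$$
This matrix is symmetric, because the $\omega_i$ are closed. Suppose that it vanishes on $D$. Then, along $D$, the form $\sum_i(\partial_lb_i)\omega_i$ is a multiple of $\d s_g$ for each $l<g$. Hence $(b_1:\dots:b_g)$ is constant on any geometric component $D_0$. It follows that a $(g-1)$-dimensional space of invariant vector fields is tangent to $D_0$. Integrating these over $\CC$, we find that the stabiliser of $D_0$ has dimension $g-1$, contrary to our hypothesis.

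A linear change of $s_1,\dots,s_{g-1}$ therefore makes $Q_{11}$ non-zero on $D$, and we finish by shrinking $U$.
\end{proof}

We also fix finitely many affine open subsets $U^{(\nu)}\subset A$, each meeting $D$ and equipped with \'etale coordinates, which together cover $D$. We shrink $U$ so that it lies in all of them, and spread everything out over $\fo_{k,S}$. Finally, we fix a presentation of $\OO(\cU)$ with generators $X_1,\dots,X_N$, where $X_j=s_j$ for $j\leq g$.

For $(c_2,\dots,c_{g-1})\in\FF_p^{g-2}$, the equations
$$
s_2=c_2,\quad\dots,\quad s_{g-1}=c_{g-1},\quad s_g=0
$$
define a smooth curve in $\cU\otimes\FF_p\subset\mathbb{A}^N$ on which $t$ is an \'etale coordinate. By B\'ezout's theorem it has $O(1)$ components, each of degree $O(1)$. We call a component a \emph{slice} if it has an $\FF_p$-point, in which case it is geometrically integral. There are $O(p^{g-2})$ slices, and they contain all but $O(p^{g-2})$ points of $\cD(\FF_p)$.

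Fix a slice $C^\circ=\Spec R$, with function field $K$ and smooth completion $C$. Its genus $\gamma$ is $O(1)$, as are the degrees of the functions $X_l$ and the orders of the zeros of $\d t$. Writing $L(\cdot)$ for Riemann--Roch spaces, we can thus choose an effective divisor $E$ of degree $O(1)$, with support $C\setminus C^\circ$, such that
\begin{equation}\label{eq:E}
X_l,\,b_i\in L(E)\quad\text{and}\quad\ord_P(\d t)<\ord_PE\ \text{ for all $P\in C\setminus C^\circ$.}
\end{equation}
In particular $\partial$ maps $L(jE)$ into $L((j+1)E)$. Note that \eqref{eq:curved} and \eqref{eq:E} remain true modulo $p$ after any $\FF_p$-linear change of the basis $\omega_1,\dots,\omega_g$.

\subsection{Additive characters along a slice}
We use the ring $W_2$ of Witt vectors of length two, for which $W_2(\FF_p)=\ZZ/p^2\ZZ$. Since the coordinates are \'etale, the inclusion of $C^\circ$ lifts to a unique point $\tau\in\cU(W_2(R))$ with $\tau^*s_j=(s_j,0)$ for all $j$. It specialises at each $x\in C^\circ(\FF_p)$ to a lift $\tau(x)\in\cD(\ZZ/p^2\ZZ)$.

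Let $\ft$ be the Lie algebra of $\cA\otimes\FF_p$. We identify it with the kernel of $\cA(\ZZ/p^2\ZZ)\to\cA(\FF_p)$, and we identify invariant $1$-forms with linear forms on $\ft$. The next result produces functions that behave like the truncated logarithm. They have degree $O(p)$, but their derivatives are much simpler.

\begin{lemma}\label{l:h}
Let $\psi:\cA(\ZZ/p^2\ZZ)\to\FF_p$ be a homomorphism. Let $\omega$ be its restriction to $\ft$ and write $\omega|_C=u\,\d t$. Then there exist $h,e\in R$ such that
\begin{enumerate}
\item $\psi(\tau(x))=h(x)$ for all $x\in C^\circ(\FF_p)$;
\item $\partial h=u^pt^{p-1}-e$;
\item $h\in L(cpE)$ and $e\in L(cE)$, for a positive integer $c=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $R'\mapsto\cA(W_2(R'))$ on $\FF_p$-algebras is represented by the Greenberg transform $J$ of $\cA$ (see \cite[\S9.6]{BLR}). This is a smooth connected commutative group over $\FF_p$, which is an extension of $\cA\otimes\FF_p$ by the vector group $\ft$. The Lang isogeny $J\to J$ is an \'etale torsor under $J(\FF_p)=\cA(\ZZ/p^2\ZZ)$. Pushing it out along $\psi$, we obtain homomorphisms
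$$
\kappa:J(R')\to\HH^1(R',\FF_p)=R'/\{w^p-w:w\in R'\},
$$
which are functorial in $R'$. For $R'=\FF_p$ we recover $\psi$. Lang isogenies commute with homomorphisms of algebraic groups, and so $\kappa(v)$ is the class of $\omega(v)$ for any $v\in\ft\otimes R'$. Every representative $h\in R$ of $\kappa(\tau)$ satisfies (1). We must find one whose poles are under control.

Write $\tau^*f=(f,\delta f)$ for $f\in\OO(\cU)$. For any polynomial $\Phi$ over $\ZZ_p$ we have
\begin{equation}\label{eq:delta}
\delta(\Phi(X))=\sum_l\left(\frac{\partial\Phi}{\partial X_l}(X)\right)^p\delta X_l+\Phi^\flat(X),
\end{equation}
where $\Phi^\flat$ is the polynomial $(\Phi(X_1^p,\dots,X_N^p)-\Phi^p)/p$, of degree at most $p\deg\Phi$. We apply this to the defining equations of $\cU$. We have $\delta X_l=0$ for $l\leq g$, and the Jacobian matrix with respect to the remaining variables has a left inverse over $\OO(\cU)$, since the coordinates are \'etale. Thus each $\delta X_l$ is a polynomial in $X_1,\dots,X_N$ of degree $O(p)$. By \eqref{eq:delta} the same is true of $\delta f$, for any fixed $f\in\OO(\cU)$.

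Let $P\in C\setminus C^\circ$. The map $C^\circ\to\cD$ extends to $C$, and it sends $P$ into some $\cU^{(\nu)}$. Let $z_1,\dots,z_g$ be the coordinates of this chart and write $\omega=\sum_ja_j\,\d z_j$. Let $\tau_P\in\cU^{(\nu)}(W_2(\OO_{C,P}))$ be the lift with $\tau_P^*z_j=(z_j,0)$. The points $\tau,\tau_P\in J(K)$ have the same image in $\cA(K)$, so that $\tau-\tau_P\in\ft\otimes K$. Since $(a,a')(0,y)=(0,a^py)$ in $W_2(K)$, we find that
$$
\ell_P:=\omega(\tau-\tau_P)=\sum_ja_j^p\,\delta z_j.
$$
By the previous paragraph, $\ell_P$ has a pole of order $O(p)$ at $P$.

To differentiate $\ell_P$, consider the map $\theta:W_2(K)\to\Omega^1_K$ given by
$$
\theta(y_0,y_1)=y_0^{p-1}\d y_0+\d y_1.
$$
The formulae for Witt addition and multiplication show that $\theta$ is additive, and that $\theta(yy')=y_0^p\,\theta(y')+y_0'^p\,\theta(y)$. Hence $\theta\circ\tau^*$ is a derivation, if functions act on $\Omega^1_K$ through their $p$th powers, and so it induces a map on $1$-forms. We evaluate this map on $\omega$, first in the coordinates $s_j$ and then in the coordinates $z_j$. As $s_2,\dots,s_g$ are constant on $C$, the outcome is
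\begin{equation}\label{eq:dl}
u^pt^{p-1}\d t=\sum_ja_j^pz_j^{p-1}\d z_j+\d\ell_P.
\end{equation}
The sum over $j$ is regular at $P$.

Now let $h_0\in R$ represent $\kappa(\tau)$ and let $r_P\in\OO_{C,P}$ represent $\kappa(\tau_P)$. As $\kappa$ is a homomorphism, there exists $w_P\in K$ such that
$$
h_0=r_P+\ell_P+w_P^p-w_P.
$$
We have $\HH^1(C,\OO(2\gamma E))=0$. Thus there exists $w\in R$ such that $v_P=w_P-w$ satisfies $\ord_Pv_P\geq-2\gamma\ord_PE$ for all $P\in C\setminus C^\circ$. We take
$$
h=h_0-w^p+w=r_P+\ell_P+v_P^p-v_P.
$$
Its poles have order $O(p)$. Define $e\in R$ by (2). Then \eqref{eq:dl} shows that $e\,\d t-\d v_P$ is regular at $P$, whence the poles of $e$ have order $O(1)$.
\end{proof}

\subsection{Stepanov's method}
Suppose that $b_i=0$ in $R$ for all $i>n$. Suppose also that for each $i\leq n$ we are given $h_i,e_i\in R$ satisfying parts (2) and (3) of Lemma~\ref{l:h}, with $u=u_i$. Put
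$$
\phi=\sum_{i\leq n}b_i^ph_i\in L((c+1)pE).
$$
The terms involving $t^{p-1}$ cancel on differentiating, by \eqref{eq:curved}, and we are left with
\begin{equation}\label{eq:dphi}
\partial\phi=-\sum_{i\leq n}b_i^pe_i.
\end{equation}

\begin{lemma}\label{l:indep}
There is a constant $c_1>0$ such that, if $M_1,M_2\in\NN$ and $M_1M_2\leq c_1p$, then the functions $t^\alpha\phi^\beta$ with $0\leq\alpha<M_1$ and $0\leq\beta<M_2$ are linearly independent over $K^p$.
\end{lemma}

\begin{proof}
Put $F=K^p$ and let $\cK$ be the function field of the curve $C\otimes_{\FF_p}F$. We extend $\partial$ to an $F$-linear derivation of $\cK$. Multiplication $R\otimes F\to K$ is surjective and commutes with $\partial$. Its kernel is a closed point $Q\in C^\circ\otimes F$ of degree $[K:F]=p$. The function
$$
\ve=-\sum_{i\leq n}e_i\otimes b_i^p\in\cK
$$
lies in $L(cE)$, and takes the value $\partial\phi$ at $Q$ by \eqref{eq:dphi}.

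We claim that $\ve\notin\partial\cK$. The derivation $\partial^p$ kills $F(t)$, and so it vanishes on the separable extension $\cK$. It therefore suffices to show that $\partial^{p-1}\ve\neq0$. Applying $\partial^{p-1}$ to part (2) of Lemma~\ref{l:h} gives $\partial^{p-1}e_i=-u_i^p$, whence
$$
\partial^{p-1}\ve=\sum_{i\leq n}u_i^p\otimes b_i^p.
$$
If this were zero, then $\sum_iu_i\otimes b_i$ would vanish in $R\otimes_{\FF_p}R$. Applying $\partial\otimes1$ and multiplying out would give $\sum_ib_i\,\partial u_i=0$, contradicting \eqref{eq:curved}. This proves the claim.

For monic $\Phi\in\cK[Z]$, let $\mathfrak m(\Phi)$ be the least effective divisor such that the coefficients of $\Phi$ lie in $L(\mathfrak m(\Phi))$. Gauss's lemma gives $\mathfrak m(\Phi_1\Phi_2)=\mathfrak m(\Phi_1)+\mathfrak m(\Phi_2)$.

Suppose that there is a non-trivial relation $\sum_\beta f_\beta(t)\phi^\beta=0$, in which the $f_\beta\in F[t]$ have degree less than $M_1\leq p$. The leading coefficient of $\sum_\beta f_\beta(t)Z^\beta$ does not vanish at $Q$, because $t\in K$ has degree $p$ over $F$. We divide by this coefficient and pass to a suitable irreducible factor. This gives a monic irreducible polynomial $\Phi=\sum_jy_jZ^j\in\cK[Z]$, of degree $d$ with $1\leq d<M_2$, such that
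$$
\deg\mathfrak m(\Phi)\leq M_1\deg E.
$$
Its coefficients are regular at $Q$ and its reduction at $Q$ has the root $\phi$.

On differentiating, we see that $\phi$ is also a root of the reduction of
$$
\Phi^\partial=\sum_j(\partial y_j)Z^j+\ve\,\frac{\d\Phi}{\d Z}.
$$
This polynomial has degree at most $d-1$. Since $\partial$ is a regular vector field on $C^\circ\otimes F$, it follows from \eqref{eq:E} that its coefficients lie in $L(2\mathfrak m(\Phi)+cE)$. The resultant of $\Phi$ and $\Phi^\partial$, formed in degrees $d$ and $d-1$, therefore vanishes at $Q$ and has a polar divisor of degree at most $M_2(3M_1+c)\deg E$. This is less than $p=\deg Q$ if $c_1$ is small enough, and then the resultant is zero. As $\Phi$ is irreducible we must have $\Phi^\partial=0$. The coefficient of $Z^{d-1}$ now gives $\partial y_{d-1}+d\ve=0$. Since $d<p$, this contradicts the claim.
\end{proof}

\begin{lemma}\label{l:Stepanov}
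The function $\phi$ has $O(p^{2/3})$ zeros in $C^\circ(\FF_p)$.
\end{lemma}

\begin{proof}
Let $M_1=\lfloor p^{2/3}\rfloor$, $M_2=\lfloor c_1p^{1/3}\rfloor$ and $M_3=\lceil c_2p^{1/3}\rceil$, where $c_2$ is a large constant. We may assume that $M_3\leq M_1$. Consider
$$
\Psi=\sum_{\alpha<M_1}\sum_{\beta<M_2}\sum_{\nu<M_3}\xi_{\alpha\beta\nu}\,t^{p\nu}t^\alpha\phi^\beta,
$$
with coefficients $\xi_{\alpha\beta\nu}\in\FF_p$. Lemma~\ref{l:indep} shows that $\Psi\neq0$ unless all of the coefficients vanish.

Let $j<M_1$. By Leibniz's rule, $\partial^j(t^{p\nu}t^\alpha\phi^\beta)$ is an integral linear combination of terms
$$
t^{p\nu}t^{\alpha'}\phi^{\beta'}(\partial^{l_1}\phi)\cdots(\partial^{l_q}\phi),
$$
where $\alpha'\leq\alpha$ and the $l_1,\dots,l_q\geq1$ have sum at most $j$. Furthermore, \eqref{eq:dphi} gives $\partial^l\phi=-\sum_ib_i^p\,\partial^{l-1}e_i$. In the resulting expression for $\partial^j\Psi$, replace $\phi$ by $0$, $t^{p\nu}$ by $t^\nu$ and $b_i^p$ by $b_i$. This produces a function $\Psi_j$, depending linearly on the coefficients, which agrees with $\partial^j\Psi$ at every zero of $\phi$ in $C^\circ(\FF_p)$. It lies in $L((c+3)M_1E)$, a space of dimension $O(M_1)$.

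Asking that $\Psi_j=0$ for all $j<M_1$ thus imposes $O(M_1^2)$ linear conditions on $M_1M_2M_3$ unknowns. There is a non-trivial solution if $c_2$ is large enough. As $M_1<p$ and $t$ is an \'etale coordinate, the corresponding function $\Psi\neq0$ vanishes to order at least $M_1$ at each of the zeros in question. Its polar divisor has degree $O(M_1+pM_2+pM_3)=O(p^{4/3})$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:local}}
Let $W=H\cap\ft$. Choose the basis of invariant forms modulo $p$ so that $\omega_1,\dots,\omega_n$ span the annihilator of $W$. Let $x$ be an $\FF_p$-point on a slice $C^\circ$. Its lifts to $\cD(\ZZ/p^2\ZZ)$ are the points $\tau(x)+v$ for which $v\in\ft$ satisfies
\begin{equation}\label{eq:lift}
\sum_ib_i(x)\omega_i(v)=0.
\end{equation}
Its lifts to $H$, if there are any, form a translate of $W$. Hence $x$ has at most $\#W$ lifts to $H\cap\cD(\ZZ/p^2\ZZ)$, and at most $\#W/p$ unless $b_i(x)=0$ for all $i>n$. Call $x$ \emph{tangential} if $b_i(x)=0$ for all $i>n$ and $x$ has at least one such lift.

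We claim that $C^\circ$ has $O(p^{2/3})$ tangential points. This is clear if $b_i\neq0$ in $R$ for some $i>n$, so we assume otherwise. For $i\leq n$ there is a homomorphism $H+\ft\to\FF_p$ that vanishes on $H$ and equals $\omega_i$ on $\ft$. The subgroup $H+\ft$ has index $I$, which is prime to $p$. The homomorphism therefore extends to
$$
\psi_i:\cA(\ZZ/p^2\ZZ)\to\FF_p.
$$
Let $h_i$ be the function that Lemma~\ref{l:h} attaches to $\psi_i$. If $\tau(x)+v\in H$ then $h_i(x)+\omega_i(v)=0$ for $i\leq n$. Combining this with \eqref{eq:lift}, we see that every tangential point is a zero of $\phi=\sum_{i\leq n}b_i^ph_i$. The claim now follows from Lemma~\ref{l:Stepanov}.

There are $O(p^{g-1})$ points in $\cD(\FF_p)$, of which $O(p^{g-2})$ lie on no slice. Summing over the slices gives
$$
\#\left(H\cap\cD(\ZZ/p^2\ZZ)\right)\ll\#W\left(p^{g-2}+p^{g-2}\cdot p^{2/3}\right).
$$
Since $\#H=\#W\cdot\#\cA(\FF_p)/I\gg p^g\,\#W/I$, this completes the proof. \qed

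\section{Reductions of Mordell--Weil groups}\label{s:orders}

The usual pigeonhole argument \cite{Mat,GM,AG} shows that a group of rank $r$ has reductions of order at least $(\Norm\fp)^{r/(r+2)-\ve}$ for almost all $\fp$. This is less than $\Norm\fp$, whereas we need an order close to $(\Norm\fp)^g$. We shall use one interpolation determinant at many primes, in the manner of Salberger's global determinant method \cite{Sal}. The resulting exponent $gr/(r+2g)$ also occurs in Waldschmidt's work \cite{Wal} on $p$-adic closures.

We need the following special case of the zero estimates of Masser and W\"ustholz \cite{MW} and Philippon \cite[Thm.~2.1]{Phi}.

\begin{lemma}\label{l:zero}
Let $A\subset\PP^N$ be a geometrically simple abelian variety of dimension $g$. There is a constant $c_A$ with the following property. Let $\Sigma\subset A(\bar k)$ be a finite set containing $0$. If a form of degree $d\geq1$ vanishes on the $g$-fold sumset $\Sigma+\dots+\Sigma$, but not on $A$, then $\#\Sigma\leq c_Ad^g$.
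\end{lemma}

\begin{lemma}\label{l:orders}
Let $A$ be geometrically simple and let $\Gamma\subset A(k)$ have rank $r\geq1$. Then
$$
\#\{\fp\notin S:\#\Gamma_\fp\leq y\}\ll y^{1/g+2/r}
$$
for all $y\geq2$.
\end{lemma}

\begin{proof}
Embed $\cA$ in $\PP^N$ over $\fo_{k,S}$ using a symmetric divisor. Choose $d\ll y^{1/g}$ so that the forms of degree $d$, taken modulo the ideal of $A$, make up a space of dimension $q$ with $2y\leq q\ll y$. Let $f_1,\dots,f_q$ be a basis of monomials.

Let $P_1,\dots,P_r\in\Gamma$ be independent and let $\Sigma=\{\sum n_iP_i:0\leq n_i\leq M\}$. We can take $M\ll y^{1/r}$ so that $\#\Sigma>c_Ad^g$. By Lemma~\ref{l:zero}, the $f_i$ remain linearly independent on the $g$-fold sumset of $\Sigma$. Hence there are points $x_1,\dots,x_q\in\Gamma$ of logarithmic height $O(M^2)$, with coordinate vectors $\mathbf{x}_1,\dots,\mathbf{x}_q$, such that
$$
\mathfrak d=\det\left(f_i(\mathbf{x}_j)\right)\neq0.
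$$

Normalise the absolute values of $k$ in the usual way, so that the product formula holds, and consider the ratio
$$
\rho_v=\frac{|\mathfrak d|_v}{\prod_j\|\mathbf{x}_j\|_v^d}.
$$
This is unchanged on rescaling the $\mathbf{x}_j$. It is at most $1$ at the finite places and at most $(q!)^2$ at the infinite places. If $\#\Gamma_\fp\leq y$, scale the $\mathbf{x}_j$ to be primitive at $\fp$. They represent at most $y$ points modulo $\fp$, so that the matrix has rank at most $q/2$ over $\FF_\fp$. Thus $\rho_\fp\leq(\Norm\fp)^{-q/2}$. The product formula now yields
$$
q\sum_{\#\Gamma_\fp\leq y}\log\Norm\fp\ll qdM^2+q\log q\ll qy^{1/g+2/r}.\qedhere
$$
\end{proof}

\begin{corollary}\label{c:index}
Let $\Gamma\subset A(k)$ be large. Then there exists $\eta>0$ such that
$$
[\cA(\FF_\fp):\Gamma_\fp]\leq(\Norm\fp)^{1/3-\eta}
$$
for all but $O(X^{1-\eta})$ primes of norm at most $X$.
\end{corollary}

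\begin{proof}
Let $g_i=\dim A_i$ and put $\sigma=(6g-1)/(6g+1)$. We apply Lemma~\ref{l:orders} to $\Gamma\cap A_i(k)$, with $y=X^{\sigma g_i}$. This group has rank at least $6gg_i$, and so the number of primes at which its reduction has order at most $y$ is
$$
\ll X^{\sigma(1+1/(3g))}=X^{1-1/(18g^2+3g)}.
$$
The isogeny $\prod A_i\to A$ has a fixed degree. For all of the remaining primes with $X/2<\Norm\fp\leq X$ we therefore have $\#\Gamma_\fp\gg X^{\sigma g}$, and the index is $O(X^{2g/(6g+1)})$. Since $2g/(6g+1)<1/3$, the result follows on summing over dyadic intervals.
\end{proof}

\section{Equidistribution on divisors}\label{s:Cheb}

We keep the notation and hypotheses of Theorem~\ref{t:Cheb}. By resolution of singularities we may assume that $\cV$ is the complement of a relative normal crossings divisor in a smooth proper $\fo_{k,S}$-scheme. We fix a prime number $\ell$ and put the primes above it into $S$.

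\subsection{A character sum}

\begin{lemma}\label{l:char}
Let $\fp\notin S$ be such that $\fo_\fp=\ZZ_p$. Let $\chi$ be a non-trivial character of $\cA(\FF_p)$ whose order is prime to $p$. Then
$$
\sum_{z\in\Sigma_\fp}\chi(z)\ll p^{g-3/2},
$$
uniformly in $\chi$.
\end{lemma}

\begin{proof}
The Lang isogeny gives a lisse $\bar\QQ_\ell$-sheaf $\cL_\chi$ of rank one on $\cA\otimes\FF_p$, with trace function $\chi$. It is geometrically non-trivial, since the Lang covering is geometrically connected. We expand the indicator function of $\Theta$ in irreducible characters $\rho$ of $G$, with associated sheaves $\mathcal F_\rho$ on $\cD^\circ$. By the trace formula, our sum is a bounded linear combination of traces of Frobenius on the groups
$$
\HH^i_c(\cD^\circ\otimes\bar\FF_p,\mathcal F_\rho\otimes\cL_\chi).
$$
These are direct summands of $\HH^i_c(\cV\otimes\bar\FF_p,\cL_\chi)$, and the eigenvalues have modulus at most $p^{i/2}$ by Deligne's theorem \cite[Thm.~3.3.1]{Del}. It remains to show that the latter groups have dimension $O(1)$, and that they vanish for $i=2g-2$.

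Let $q$ be the order of $\chi$. Over $\bar\FF_p$, the sheaf $\cL_\chi$ is the summand of $[q]_*\bar\QQ_\ell$ belonging to a non-trivial character of $\cA[q]$. As $p\nmid q$, it extends to a lisse sheaf $\cL$ on $\cA$ over the strict henselisation of $\ZZ_p$, and $\cL$ is non-trivial on the geometric generic fibre. The generic point of the base has characteristic zero, so the pull-back of $\cL$ to $\cV$ is tamely ramified along the boundary. Its compactly supported cohomology is therefore the same on the geometric special and generic fibres \cite[\S4.7]{Kat}.

We may thus work over $\CC$, for one of the finitely many embeddings of $k$. By Poincar\'e duality we have to bound $\HH^{2g-2-i}(V(\CC),\cL^\vee)$. Now $V(\CC)$ has the homotopy type of a finite cell complex, whose number of cells bounds the cohomology of every local system of rank one. Finally $\HH^0(V(\CC),\cL^\vee)=0$, because $V$ is saturated and $\cL$ is non-trivial on $A(\CC)$.
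\end{proof}

\subsection{Proof of Theorem \ref{t:Cheb}}
Take $\eta$ as in Corollary~\ref{c:index}, with $\eta\leq1/3$. Let $\cP$ consist of the $\fp\notin S$ for which $\fo_\fp=\ZZ_p$ and
$$
I=[\cA(\FF_p):\Gamma_\fp]\leq p^{1/3-\eta}.
$$
This set omits $O(X^{1-\eta})$ primes of norm at most $X$. Let $\fp\in\cP$. We detect membership of $\Gamma_\fp$ by characters, all of which have order less than $p$. Lemma~\ref{l:char} gives
$$
\#(\Gamma_\fp\cap\Sigma_\fp)=\frac{\#\Sigma_\fp}{I}+O(p^{g-3/2}).
$$
We have $\#\cA(\FF_p)=p^g+O(p^{g-1/2})$ and $\#\Sigma_\fp\ll p^{g-1}$. Hence the $x\in\Gamma$ with $x\bmod\fp\in\Sigma_\fp$ have density
$$
\frac{\#\Sigma_\fp}{p^g}+O(Ip^{-3/2}).
$$

We must discard the points that lie on $\cD$ modulo $p^2$. As $V$ is saturated, no geometric component of $D$ is a translate of an abelian subvariety. We may therefore apply Proposition~\ref{p:local} to the image of $\Gamma$ in $\cA(\ZZ/p^2\ZZ)$. It shows that these points have density $O(Ip^{-4/3})=O(p^{-1-\eta})$, which proves the first assertion.

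The scheme $\cD^\circ$ is integral, flat over $\ZZ$ and of dimension $g$. According to the Chebotarev theorem for such schemes \cite[Thm.~9.11]{Ser12}, the number of its closed points with norm at most $X$ and Frobenius in $\Theta$ is
$$
\frac{\#\Theta}{\#G}\cdot\frac{X^g}{g\log X}+O\left(\frac{X^g}{(\log X)^2}\right).
$$
We weight each closed point by the $(-g)$th power of its norm. The points of degree greater than one over $\FF_\fp$ then contribute $O(1)$, as do those lying above primes $\fp\notin\cP$. Partial summation gives
$$
\sum_{\substack{\fp\in\cP\\ \Norm\fp\leq X}}\frac{\#\Sigma_\fp}{(\Norm\fp)^g}=\frac{\#\Theta}{\#G}\log\log X+O(1),
$$
and the second assertion follows from the first. \qed

\section{Applications}\label{s:apps}

From now on $A\otimes\bar k$ contains no elliptic curve and $\Gamma$ is large. The first of these hypotheses is only used in the following lemma.

\begin{lemma}\label{l:sat}
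Let $D^\circ$ be a smooth dense open subset of a prime divisor on $A$, and let $V\to D^\circ$ be a finite \'etale cover. Then there exists $m_0\in\NN$ such that the pull-back of $V$ along $\lambda_{x_0,m}$ is saturated, whenever $m_0\mid m$ and $x_0\in A(k)$.
\end{lemma}

\begin{proof}
We work over $\CC$. Let $V_0$ be a component of $V$, with smooth compactification $\bar V_0$. The image of $V_0$ is dense in a divisor. This divisor is not a translate of an abelian subvariety, since $A$ has no elliptic quotient. Hence the Albanese variety of $\bar V_0$ maps onto $A$. As $\pi_1(V_0)\to\pi_1(\bar V_0)$ is surjective, the image of $\pi_1(V_0)$ has finite index in $\Lambda=\HH_1(A(\CC),\ZZ)$.

Choose $m_0$ so that this image contains $m_0\Lambda$ for every $V_0$, and let $m_0\mid m$. The fundamental group of any component of the pull-back of $V_0$ is the inverse image of $m\Lambda$ in $\pi_1(V_0)$. It therefore maps onto $m\Lambda$, which is the fundamental group of the covering $\lambda_{x_0,m}$.
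\end{proof}

We record two simple facts. First, $\lambda_{x_0,m}$ takes cosets of $\Gamma$ to cosets of $\Gamma$ when $x_0\in\Gamma$. Second, if $U\subset A$ is a dense open subset, then $\Gamma\cap U(k)$ is open and dense in $\Gamma$. Indeed, any point of $U(k)$ reduces into $\cU$ at some prime, and every coset is Zariski dense.

\subsection{Proof of Theorem \ref{t:Brauer}}
If (1) holds then $b$ vanishes on $(x_0+m\Gamma)\cap U(k)$, since the Brauer group of a smooth variety injects into that of its function field. In this case (2) fails.

Suppose conversely that the zero locus of $b$ is dense in a coset $x_0+\Gamma'$. We may assume that $x_0\in U(k)$ and $b(x_0)=0$. At each prime divisor where $b$ is ramified, its residue defines a cyclic \'etale cover of a smooth dense open subset. Choose $m$ so that Lemma~\ref{l:sat} applies to all of these covers, and put $\lambda=\lambda_{x_0,m}$ and $b'=\lambda^*b$.

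We claim that $b'$ is unramified. Suppose instead that it is ramified along $D$, and let $V\to D^\circ$ be the cover given by its residue, with cyclic group $G\neq1$. Since $\lambda$ is \'etale, $V$ is a component of the pull-back of one of our covers, and so it is saturated. We shrink $\cD^\circ$ so that it meets no other component of the ramification locus.

By \cite[Cor.~2.4.3]{Har}, the following holds for almost all $\fp$. If $x\in\lambda^{-1}(U)(k)$ meets $D$ transversely above $\fp$ at a point $z\in\cD^\circ(\FF_\fp)$, then the local invariant of $b'(x)$ is, up to sign, the value of the residue character at $\Frob_z$. We apply Theorem~\ref{t:Cheb} to the large group $\Gamma'$, with $\Theta=G\setminus\{1\}$. It gives infinitely many $\fp$ for which $\Omega_\fp\subset\Gamma'$ is non-empty. For a large such $\fp$, the set $\lambda(\Omega_\fp)$ is a non-empty open subset of $x_0+\Gamma'$ on which $b$ has no zero. This contradiction proves the claim.

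By purity we have $b'\in\Br A$, and $b'(0)=0$. Let $n$ be the order of $b'$ and lift $b'$ to $\HH^2(A,\mu_n)$. The map $[n]^*$ vanishes on $\HH^j(A\otimes\bar k,\mu_n)$ for $j\geq1$. By the Hochschild--Serre spectral sequence, $[n^2]^*$ therefore sends $\HH^2(A,\mu_n)$ into the image of $\HH^2(k,\mu_n)$. Thus $[n^2]^*b'$ is constant, and evaluation at $0$ shows that it vanishes. As $\lambda\circ[n^2]=\lambda_{x_0,mn^2}$, we conclude that (1) holds. \qed

\subsection{Proof of Theorem \ref{t:fibration}}
Recall that a fibre is \emph{split} if it has a geometrically integral component of multiplicity one. We use the following form of the sparsity theorem of Loughran and Smeets \cite[Thm.~2.8]{LS} (see also \cite[Prop.~3.9]{BL}).

\begin{proposition}\label{p:sparse}
Let $\pi:Y\to A$ be as in Theorem~\ref{t:fibration}, and suppose that it is smooth away from a reduced divisor $T$. Fix a proper model of $\pi$. After enlarging $S$, there is a closed subset $\mathcal Z\subset\mathcal T$, of codimension at least $2$ in $\cA$ and containing the singular locus of $\mathcal T$, with the following property. If $x\in A(k)$ meets $T$ transversely above $\fp\notin S$, at a point outside $\mathcal Z$ whose fibre is non-split, then $Y_x(k_\fp)=\emptyset$.
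\end{proposition}

Only the components $D$ of $T$ contribute to $\Delta(\pi)$. For each of them, the extension of $k(D)$ used to define $G_D$ comes from an \'etale cover $V_D\to D^\circ$. Choose $m$ so that Lemma~\ref{l:sat} applies to every $V_D$.

Let $x_0\in\Gamma$ and write $\lambda=\lambda_{x_0,m}$. The morphism $\pi'=\pi_{x_0,m}$ satisfies the same hypotheses as $\pi$, and it is smooth away from $\lambda^{-1}(T)$. For each component $D'$ of this divisor, we may define $G_{D'}$ and $\Theta_{D'}$ using a component of the pull-back of some $V_D$. These covers are saturated.

We shrink the open subsets $\cD'^\circ$ so that they are pairwise disjoint and avoid the closed set that Proposition~\ref{p:sparse} gives for $\pi'$. This does not affect saturation. We may also assume that the geometric components of the generic fibre over $D'$ spread out over $\cD'^\circ$, together with their multiplicities and the Galois action. The fibre above $z\in\cD'^\circ(\FF_\fp)$ is then non-split whenever $\Frob_z\in\Theta_{D'}$.

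Let $\Gamma'\subset\Gamma$ have finite index. Let $\Omega_\fp(x_0)\subset\Gamma'$ be the disjoint union, over the components $D'$, of the sets $\Omega_\fp$ attached to $\Gamma'$ and $\Theta_{D'}$. Proposition~\ref{p:sparse} shows that
\begin{equation}\label{eq:insol}
Y_x(k_\fp)=\emptyset\quad\text{for all $x\in\lambda(\Omega_\fp(x_0))$},
\end{equation}
provided that $\fp\notin S$. Moreover, Theorem~\ref{t:Cheb} gives
\begin{equation}\label{eq:mass}
\sum_{\substack{\fp\notin S\\ \Norm\fp\leq X}}\mu(\Omega_\fp(x_0))\geq\Delta(\pi_{x_0,m})\log\log X+O(1),
\end{equation}
where densities are taken in $\Gamma'$. If $\Delta(\pi_{x_0,m})>0$ then some $\Omega_\fp(x_0)$ is non-empty. Hence $x_0+\Gamma'$ contains a coset above which no fibre is everywhere locally soluble. This proves (1).

For (2) we take $\Gamma'=\Gamma$ and let $x_0$ run over representatives for $\Gamma/m\Gamma$. The sets $\lambda_{x_0,m}(\Omega_\fp(x_0))$ are disjoint, and their union $\Upsilon_\fp$ satisfies
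$$
\mu(\Upsilon_\fp)\geq\frac{1}{[\Gamma:m\Gamma]}\sum_{x_0}\mu(\Omega_\fp(x_0)).
$$
It is a union of classes modulo $q\Gamma$, where $q=m\cdot\#\cA(\fo_k/\fp^2)\ll(\Norm\fp)^{2g}$. If $\Norm\fp\leq B^{1/(8g)}$ then $q\ll B^{1/4}$. Counting lattice points in a ball of radius $B^{1/2}$, we obtain
$$
\#(\Upsilon_\fp\cap\Gamma(B))=\left(1+O(B^{-1/4})\right)\mu(\Upsilon_\fp)\,\#\Gamma(B).
$$
Part (2) follows on summing over these $\fp$ and appealing to \eqref{eq:insol} and \eqref{eq:mass}. \qed

\subsection{Proof of Theorem \ref{t:powerful}}
Let $D^\circ$ be a smooth dense open subset of a component of $Z$ that meets no other component. Choose $m$ as in Lemma~\ref{l:sat} for the trivial cover of $D^\circ$. Given a coset $x_0+\Gamma'$, we apply Theorem~\ref{t:Cheb} to $\Gamma'$ and a connected component of $\lambda_{x_0,m}^{-1}(D^\circ)$, with $\Theta=G=\{1\}$. Then $\Omega_\fp\neq\emptyset$ for infinitely many $\fp$. The map $\lambda_{x_0,m}$ is \'etale on $\cA$ away from the primes dividing $m$, and so it preserves transversality there. For a large such $\fp$, the set $\lambda_{x_0,m}(\Omega_\fp)$ is therefore a non-empty open subset of $x_0+\Gamma'$, all of whose points meet $Z$ transversely above $\fp$. \qed

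\end{document}
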